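# Cuntz semigroups of pure C\*-algebras and their $\mathcal Z$-stabilizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antoine, Perera and Thiel showed that an abstract Cuntz semigroup tensorially absorbs the Cuntz semigroup of the Jiang–Su algebra $\mathcal Z$ precisely when it is almost unperforated and almost divisible. We prove that, for the Cuntz semigroup of an arbitrary C\*-algebra $A$, these two conditions hold if and only if the first-factor embedding induces an isomorphism $\mathrm{Cu}(A)\cong\mathrm{Cu}(A\otimes\mathcal Z)$. This answers a question recorded by Schafhauser, Tikuisis and White. As a main tool, we show that unital, pure C\*-algebras are $K$-stable and have cancellation of full projections.

## 1. Introduction

### 1.1. Background

Set $Z=\mathrm{Cu}(\mathcal Z)$. By [APT, Theorem 7.3.11], a Cu-semigroup $S$ satisfies $S\cong Z\otimes_{\mathrm{Cu}}S$ exactly when it is almost unperforated and almost divisible. Following Winter [Wi], a C\*-algebra is *pure* if its Cuntz semigroup has these two properties.

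This theorem does not compute $\mathrm{Cu}(A\otimes\mathcal Z)$, because the natural map
$$\tau_{A,\mathcal Z}\colon \mathrm{Cu}(A)\otimes_{\mathrm{Cu}}Z\to\mathrm{Cu}(A\otimes\mathcal Z)$$
need not be an isomorphism. It fails to be one for $A=C([0,1])$; see [APT, Corollary 6.4.5]. It has remained open whether every pure C\*-algebra has the same Cuntz semigroup as its $\mathcal Z$-stabilization, or indeed as any $\mathcal Z$-stable algebra. See the discussion following Proposition 23 in [STW], Problem LXXVI there, and [APTV, Section 5].

The answer is positive for separable, simple algebras [STW, Proposition 23], where Lin's stable rank one theorem [Li] is available. For separable, nuclear algebras, a recent preprint [OA] deduces $\mathcal Z$-stability itself from comparison and divisibility. Neither route is available in general, since pure algebras need not have stable rank one and need not be $\mathcal Z$-stable.

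### 1.2. Absorption of the Jiang–Su algebra

We settle the question for all C\*-algebras (see Theorem 5.7).

**Theorem.** *Let $A$ be a C\*-algebra. Then the following are equivalent:*

1. *$\mathrm{Cu}(A)$ is almost unperforated and almost divisible.*
2. *$\mathrm{Cu}(A)\cong Z\otimes_{\mathrm{Cu}}\mathrm{Cu}(A)$.*
3. *The map $a\mapsto a\otimes1$ induces an isomorphism $\mathrm{Cu}(A)\to\mathrm{Cu}(A\otimes\mathcal Z)$.*
4. *$\mathrm{Cu}(A)$ is isomorphic to the Cuntz semigroup of a $\mathcal Z$-stable C\*-algebra.*

The new implication is (1)⇒(3). Under almost unperforation alone, the map in (3) need not even be injective; see Example 6.3.

The proof attaches to a Cuntz comparison the ideal generated by the room it leaves unused. Modulo this ideal one compares projections, and inside it one uses strict comparison. The results of Section 4 allow us to join the two parts.

### 1.3. Nonstable $K$-theory

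The projections are handled by the following result (see Theorem 3.6).

**Theorem.** *Let $A$ be a unital, pure C\*-algebra. Then $U_n(A)\to U_{n+1}(A)$ is a weak homotopy equivalence for every $n\ge1$. Moreover, full projections over $A$ with the same $K_0$-class are Murray–von Neumann equivalent.*

For $\mathcal Z$-stable algebras this is due to Jiang [Ji]; see also [Hu]. For separable, simple, pure algebras, cancellation and $K_1$-bijectivity follow from [Li], [Ri] and [Cu]. Without regularity assumptions, $K_1$-injectivity can fail even for simple algebras [To].

## 2. Cuntz comparison in pure C\*-algebras

This section fixes notation and lists the standard facts that we use.

**2.1.** For $a\in A_+$, we write $\mathrm{Her}(a)=\overline{aAa}$, and $p_a\in A^{**}$ for the support projection. For $x\in\mathrm{Cu}(A)$, we write $\hat x$ for the function $\lambda\mapsto\lambda(x)$ on the functionals of $\mathrm{Cu}(A)$. The following axioms hold by [APT, Proposition 4.6].

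- **(O5)** If $x+y\le z$, $x'\ll x$ and $y'\ll y$, then there is $s$ with $x'+s\le z\le x+s$ and $y'\le s$.
- **(O6)** If $x'\ll x\le y+z$, then $x'\le y_0+z_0$ for some $y_0\le x,y$ and $z_0\le x,z$.

A positive element $a$ lies in the ideal generated by $b\in A_+$ if and only if $[a]\le\infty[b]$. The images of $x,y$ in $\mathrm{Cu}(A/I)$ satisfy $\bar x\le\bar y$ if and only if $x\le y+z$ for some $z\in\mathrm{Cu}(I)$; see [APT, Section 5.1]. Bars over elements denote images in a quotient.

**2.2.** Let $a,b\in A_+$.

- **(C1)** We have $x^*x\sim xx^*$. We have $[a+b]\le[a]+[b]$, with equality if $ab=0$. If $a\in\mathrm{Her}(b)$, then $a\precsim b$, and $RaR\in\mathrm{Her}(RbR)$ for every self-adjoint $R\in\tilde A$.
- **(C2)** If $h\in\tilde A$ is self-adjoint, $h_+\in A$ and $h\le b$, then $h_+\precsim b$. Indeed, $h_+^3\le h_+bh_+$.
- **(C3)** Let $x=v|x|$ be the polar decomposition of $x\in A$. Then $v\,\mathrm{Her}(x^*x)\subset A$, and $c\mapsto vcv^*$ is an isomorphism $\mathrm{Her}(x^*x)\to\mathrm{Her}(xx^*)$ that preserves Cuntz classes. If $a\precsim b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=x^*x$ for some $x$ with $xx^*\in\mathrm{Her}(b)$.
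- **(C4)** If $y_1+y_2\le[b]$ and $y_i'\ll y_i$, then there are orthogonal $c_1,c_2\in\mathrm{Her}(b)_+$ with $y_i'\ll[c_i]\le y_i$. If $y_1=y_2$, we can arrange $c_1\sim c_2$. This follows by applying (C3) to an orthogonal sum of representatives.

**2.3.** *Almost unperforation* means that $(n+1)x\le ny$ implies $x\le y$. *Almost divisibility* means that for $x'\ll x$ and $n\ge1$ there is $y$ with $ny\le x$ and $x'\le(n+1)y$. Pureness passes to stabilizations, hereditary subalgebras and quotients. Every $\mathcal Z$-stable algebra is pure; see [Rø] and [APTV, Proposition 5.2].

Let $A$ be pure.

- **(P1)** If $\hat x\le t\hat y$ for some $t\in(0,1)$, then $x\le y$; see [APT, Theorem 5.2.18].
- **(P2)** The semigroup $\mathrm{Cu}(A)$ has a $Z$-multiplication, which is preserved by Cu-morphisms between such semigroups; see [APT, Sections 7.1 and 7.3]. We write $t\cdot x$ for the product with the soft element $t\in(0,\infty)\subset Z$, and $1'\cdot x$ when $t=1$. The $n$-fold sum is written $nx$. We have $\widehat{t\cdot x}=t\hat x$, and $1'\cdot x\le x\le t\cdot x$ for $t>1$. If $s<t$ and $x\ll y$, then $s\cdot x\ll t\cdot y$.
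- **(P3)** If $x\ll[b]$, then there are orthogonal, Cuntz equivalent, positive contractions $k,k'\in\mathrm{Her}(b)$ with $x\le3[(k-\frac12)_+]$.

To obtain (P3), choose $y'\ll y$ with $2y\le[b]$ and $x\le3y'$. Then apply (C4), followed by the function $\min(1,nt)$ for large $n$.

## 3. Nonstable $K$-theory of pure C\*-algebras

The goal of this section is Proposition 3.5, which says that partial isometries with a given initial projection and full complements are homotopic. Theorem 3.6 follows from it.

For positive elements, we write $c\perp_\varepsilon d$ if $\|p_cp_d\|\le\varepsilon$. This relation passes to positive elements of $\mathrm{Her}(c)$ and $\mathrm{Her}(d)$. The first two lemmas are variants of Kirchberg's squeezing property [Ki] for algebras that may have traces. The use of a spare orthogonal copy to construct homotopies goes back to Cuntz [Cu].

**Lemma 3.1.** *Let $A$ be pure, let $p,q\in A$ be projections, and let $\varepsilon>0$. Then there are $c\in(pAp)_+$ and $d\in(qAq)_+$ with $c\perp_\varepsilon d$, $[p]\le4[c]$ and $[q]\le4[d]$.*

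*Proof.* Set $\delta=\varepsilon/24$, let $T=qp=v|T|$, and set
$$x=[(|T|-\delta)_+]=[(|T^*|-\delta)_+].$$
Apply (P3) to $x$ to obtain $k,k'\in\mathrm{Her}((|T|-\frac\delta2)_+)$. Set $g=\max(|T|,\frac\delta2)^{-1}\in\tilde A$ and $l_0=vgk'gv^*\in qAq$. Then $x\ll3[k']=3[l_0]$, and
$$l_0k=l_0Tk=vgk'g|T|k=vgk'k=0.$$
For large $n$, the contraction $l=\min(1,nl_0)$ satisfies $x\le3[(l-\frac12)_+]$ and $lk=0$.

Let $\varphi\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\delta]$ and to $0$ on $[2\delta,\infty)$. Set $k_1=\varphi(|T|)p$ and $l_1=\varphi(|T^*|)q$. Then $\|qk_1\|,\|l_1p\|\le2\delta$, so $\|(l+l_1)(k+k_1)\|\le6\delta$. Hence the elements
$$c=(k+k_1-\tfrac12)_+,\qquad d=(l+l_1-\tfrac12)_+$$
satisfy $\|p_dp_c\|\le24\delta$. Since $(|T|-\delta)_++(k_1-\frac12)_+$ is invertible in $pAp$, (C2) gives $[p]\le x+[c]\le4[c]$. The estimate for $q$ is proved in the same way. ∎

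**Lemma 3.2.** *Let $A$ be unital and pure, let $a,b\in A_+$ satisfy $[1]\le n[a],n[b]$, and let $\varepsilon>0$. Then there are $c\in\mathrm{Her}(a)_+$ and $d\in\mathrm{Her}(b)_+$ with $c\perp_\varepsilon d$ and $[1]\le6n[c],6n[d]$.*

*Proof.* For a positive contraction $e$, set $r(e)=(b(\varepsilon^2-e)b)_+$ and $d(e)=b\,r(e)\,b$. These elements of $\mathrm{Her}(b)$ are Cuntz equivalent by (C1). They have the following properties.

- (a) If $c\ge0$ and $ec=c$, then $c\perp_\varepsilon d(e)$.
- (b) We have $[b]\le[d(e)]+[e]$.
- (c) If $0\le e'\le e$, then $d(e)\precsim d(e')$.
- (d) If $d'\in\mathrm{Her}(b)_+$ and $d'\perp_{\varepsilon/2}e$, then $d'\precsim d(e)$.

For (a), the element $y=b\,r(e)$ satisfies $y^*ey\le\varepsilon^2y^*y$. Thus $p_{d(e)}ep_{d(e)}\le\varepsilon^2$, while $p_c\le e$. Property (b) follows from $\varepsilon^2b^2\le r(e)+beb$, and (c) follows from (C2). For (d), we have $d'(\varepsilon^2-e)d'\ge\frac34\varepsilon^2d'^2$. Approximating $d'$ by elements $by$, we find for each $\eta>0$ some $y$ with $\frac34\varepsilon^2d'^2-\eta\le y^*r(e)y$. Now apply (C2).

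Choose $x_0$ with $2nx_0\le[1]\le(2n+1)x_0$. Then $x_0\le[a]$ by almost unperforation. By (C4) and functional calculus, there are positive contractions $e,c_0\in\mathrm{Her}(a)$ with
$$ec_0=c_0,\qquad 2n[e]\le[1]\le3n[c_0].$$

Let $I$ be the ideal generated by $d(e)$. By (b), we have $2[\bar1]\le2n[\bar e]\le[\bar1]$ in $\mathrm{Cu}(A/I)$. By almost unperforation, every full positive element of $A/I$ therefore Cuntz dominates $\bar1$. In particular, $\mathrm{Her}(\bar c_0)$ and $\mathrm{Her}(\bar b)$ contain full projections. Lemma 3.1 yields $c_1\in\mathrm{Her}(c_0)_+$ and $d'\in\mathrm{Her}(\bar b)_+$ such that $\bar c_1$ and $d'$ are full in $A/I$ and $\bar c_1\perp_{\varepsilon/2}d'$.

We have $[c_0]\le[1]\le[c_1]+z$ for some $z\in\mathrm{Cu}(I)$. Choose $x\ll[c_0]$ with $[1]\le3nx$. By (O6) and (C4), there is a positive $k\in\mathrm{Her}(c_0)\cap I$ with $x\le[c_1]+[k]$. Hence $c_2=c_1+k$ satisfies $[1]\le6n[c_2]$. Choose $\eta>0$ such that $c=(c_2-\eta)_+$ satisfies the same inequality. Set $e'=\min(1,c_2/\eta)$ and $d=d(e')$. Then $c\perp_\varepsilon d$ by (a).

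Since $e'\le p_{c_0}\le e$, the ideal generated by $d$ contains $I$, by (c). Applying (d) in $A/I$ shows that $\bar d$ is full. Thus $d$ is full. By (b), we have $2[1]\le2n[d]+[1]$. Hence $\lambda([1])\le2n\lambda([d])$ whenever $\lambda([1])<\infty$. For all other functionals the same inequality follows from fullness. Now (P1) gives $[1]\le6n[d]$. ∎

The next lemma lets us work over $C(X,A)$ without knowing that this algebra is pure. For that problem, see [SV].

**Lemma 3.3.** *Let $A$ be unital and pure, let $X\subset\mathbb R^m$ be compact, and let $n\ge1$. Then there is $N$ with the following property. Let $p,q\in C(X,A)$ be projections with $[1]\le n[p(\xi)],n[q(\xi)]$ for all $\xi$, let $f\in A$ be a positive contraction with $N[f]\le[1]$, and let $\varepsilon>0$. Then there are $s\in pC(X,A)$ and $t\in qC(X,A)$ with*
$$\|s^*s-(2f-1)_+\|\le\varepsilon,\qquad\|t^*t-(2f-1)_+\|\le\varepsilon,\qquad\|s^*t\|\le\varepsilon.$$

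*Proof.* Set $D=3^m$ and $N=6^{4D}n+1$. Let $\delta>0$. Using a fine cubical grid, choose finitely many continuous functions $\varphi_i\ge0$ on $X$, and points $\xi_i\in X$, such that:

- $\sum_i\varphi_i^2=1$;
- for each $i$ there are at most $D$ indices $j$ with $\varphi_i\varphi_j\ne0$;
- $p$ and $q$ are within $\delta$ of $p(\xi_i)$ and $q(\xi_i)$ wherever $\varphi_i\neq0$.

Form a graph with vertices $(i,0)$ and $(i,1)$, joining distinct vertices whose functions have nonzero product. All degrees are less than $2D$, so the edges can be partitioned into $4D$ matchings. Place $p(\xi_i)$ at $(i,0)$ and $q(\xi_i)$ at $(i,1)$, and apply Lemma 3.2 along one matching after another. We obtain positive elements $c_{i,\nu}$ in the respective corners, with $[1]\le(N-1)[c_{i,\nu}]$, such that adjacent elements are related by $\perp_\delta$.

By almost unperforation, $f\precsim c_{i,\nu}$. By (C3), there is $s_{i,\nu}$ with $s_{i,\nu}^*s_{i,\nu}=(2f-1)_+$ and $s_{i,\nu}s_{i,\nu}^*\in\mathrm{Her}(c_{i,\nu})$. Set $s=p\sum_i\varphi_is_{i,0}$ and $t=q\sum_i\varphi_is_{i,1}$. At each point at most $D$ summands are nonzero, so the required estimates hold if $\delta$ is small in terms of $D$ and $\varepsilon$. ∎

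**Lemma 3.4.** *Let $A$ be unital and pure, and let $N\ge1$. Then there are positive contractions $e_j,f_j\in A$, for $j=1,\dots,K$, with $f_je_j=e_j$, $N[f_j]\le[1]$ and $(1-e_1)\cdots(1-e_K)=0$.*

*Proof.* Set $K=7N$ and $g_K=c_K=1$. Using (P2), (C4) and functional calculus, choose successively for $j=K-1,\dots,1$ positive contractions $g_j,c_j\in\mathrm{Her}(c_{j+1})$ with
$$g_jc_j=c_j,\qquad\tfrac{j-1/2}{K}\cdot[1]\le[c_j]\le[g_j]\le\tfrac jK\cdot[1].$$
Set $g_j=0$ for $j\le0$ and $g_j=1$ for $j>K$. Then $g_ig_j=g_j$ for $i>j$. The elements $e_j=g_{j+1}-g_{j-1}$ and $f_j=g_{j+2}-g_{j-2}$ therefore satisfy $f_je_j=e_j$.

Let $\chi$ be a character of the commutative algebra generated by the $g_j$. If $j$ is minimal with $\chi(g_j)\ne0$, then $\chi(e_j)=1$. Hence the product in the statement vanishes.

Finally, $f_j$ and $g_{j-3}$ are orthogonal elements of $\mathrm{Her}(g_{j+2})$. This gives $\widehat{[f_j]}\le\frac6K\widehat{[1]}$, and (P1) applies. ∎

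**Proposition 3.5.** *Let $A$ be unital and pure, let $r\in A$ be a projection, and let $X\subset\mathbb R^m$ be compact. Let $v,w\in C(X,A)$ satisfy $v^*v=w^*w=r$, and assume that $1-vv^*$ and $1-ww^*$ are full at every point of $X$. Then $w=uv$ for some $u$ in the identity component $U_0(C(X,A))$ of the unitary group.*

*Proof.* This group acts on the partial isometries with initial projection $r$. If two of them satisfy $\|v_1-v_2\|<\frac12$, then
$$y=v_2v_1^*+(1-v_2v_2^*)(1-v_1v_1^*)\tag{3.1}$$
satisfies $\|y-1\|<1$ and $y|y|^{-1}v_1=v_2$. So they lie in the same orbit, and hence so do any two that are homotopic.

By compactness, there is $n$ such that $n$ times the class of each complement dominates $[1]$ at every point. The same $n$ works throughout the orbits of $v$ and $w$. Take $N$ from Lemma 3.3, and apply Lemma 3.4 in $rAr$ to obtain $e_j$ and $f_j$.

**Claim.** *Let $v',w'$ lie in the orbits of $v,w$, let $e=e_j$, and let $\eta>0$. Then there are $v'',w''$ in the respective orbits, and $L\in C(X,A)$ with $\|L\|\le3$, such that*
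$$\|v''-w''-L(v'-w')(r-e)\|<\eta.$$

Apply Lemma 3.3 to $1-v'v'^*$, $1-w'w'^*$, $f_j$ and a small $\varepsilon$ to obtain $s$ and $t$. We write $\approx$ for equality up to an error that tends to $0$ with $\varepsilon$. For $\theta\in[0,1]$, set $k_\theta=(2\theta e-\theta^2e^2)^{1/2}$, and set $k=k_1$. Note that $(2f_j-1)_+k_\theta=k_\theta$.

The path $y_\theta=v'(r-\theta e)+sk_\theta$ starts at $v'$ and satisfies $y_\theta=y_\theta r$ and $y_\theta^*y_\theta\approx r$. Taking polar parts gives $v''\approx v'(r-e)+sk$ in the orbit of $v$. Likewise, there is $w_1\approx w'(r-e)+tk$ in the orbit of $w$.

The skew-adjoint element $H=\frac\pi2(st^*-ts^*)$ satisfies $Htk\approx\frac\pi2sk$ and $Hsk\approx-\frac\pi2tk$. Hence $\exp(H)tk\approx sk$. Setting $w''=\exp(H)w_1$, we obtain
$$v''-w''\approx(v'-\exp(H)w')(r-e).$$
We have $\exp(H)=1+YH$ for the contraction $Y=\int_0^1\exp(\theta H)\,d\theta$. Since $t^*w'=s^*v'=0$, we also have $Hw'=\frac\pi2ts^*(v'-w')$. Thus $L=1-\frac\pi2Yts^*$ proves the claim.

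Apply the claim for $j=1,\dots,K$ in turn. Since $(r-e_1)\cdots(r-e_K)=0$, the two orbits contain elements at distance at most $3^K\eta$. Taking $\eta$ small shows that the orbits agree. ∎

**Theorem 3.6.** *Let $A$ be a pure C\*-algebra.*

1. *If $A$ is unital, then $U_n(A)\to U_{n+1}(A)$ is a weak homotopy equivalence for every $n\ge1$. In particular, $U(A)/U_0(A)\cong K_1(A)$.*
2. *Let $p,q\in A\otimes\mathcal K$ be projections that generate the same ideal $I$ and have the same class in $K_0(I)$. Then $p$ and $q$ are Murray–von Neumann equivalent.*

*Proof.* (1) We use the standard fibration argument, as in [Ri]. Let $r$ be the last diagonal matrix unit in $M_{n+1}(A)$. Let $\mathcal S$ be the space of $v\in M_{n+1}(A)$ such that $v^*v=r$ and $1-vv^*$ is full. By Proposition 3.5, the map $U_{n+1}(A)\to\mathcal S$, $u\mapsto ur$, is surjective, and $\mathcal S$ is weakly contractible. Formula (3.1) provides local sections, so this map is a fibre bundle with fibre $U_n(A)$. The long exact sequence of homotopy groups gives the result.

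(2) Set $C=p(A\otimes\mathcal K)p$. Since $K_0(C)\cong K_0(I)$, there is $n$ such that $q\oplus p^{\oplus n}$ is equivalent to $p^{\oplus(n+1)}$. Hence $M_{n+1}(C)$ contains $v$ such that $v^*v=r:=0\oplus p^{\oplus n}$ and $1-vv^*$ is equivalent to $q$. Applying Proposition 3.5 to $v$ and $r$ shows that $1-vv^*$ is equivalent to $1-r=p\oplus0$. ∎

## 4. Small boundaries and cancellation

Cutting a positive element at a spectral value loses the part of the element at that value. We control this loss in Lemmas 4.2 and 4.3, and we show in Lemma 4.4 how to cancel it. Lemma 4.2 plays the role that tracial approximate oscillation zero plays for simple algebras in [Li].

**4.1.** Let $h\in A_+$, and let $U\subset(0,\infty)$ be open. We set $h_U=f(h)$, where $f(t)=\operatorname{dist}(t,\mathbb R\setminus U)$. The support of $h_U$ is the spectral projection $1_U(h)$. If $U'$ has compact closure in $U$, then $[h_{U'}]\ll[h_U]$.

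Let $k\in\mathrm{Her}(h_U)_+$. Then $1_U(h)$ commutes with $h+k$, and $h+k$ agrees with $h$ on the complement of this projection. In particular, $(h+k)_V\in\mathrm{Her}(h_U)$ for every open $V\subset U$.

**Lemma 4.2.** *Let $A$ be pure, let $h\in A_+$, let $U=(\alpha,\beta)$ with $0<\alpha<\beta<\infty$, and let $N\ge1$. Then there are $k\in\mathrm{Her}(h_U)_+$ and a nonempty open interval $V\subset U$ with $N[(h+k)_V]\le[h_U]$.*

*Proof.* It suffices to achieve $8[(h+k)_V]\le7[h_U]$. Indeed, by 4.1 this step can be iterated to give $8^n[(h+k)_V]\le7^n[h_U]$, and almost unperforation applies once $8^n\ge N(7^n+1)$.

Choose $U'=(t-2\rho,t+2\rho)$ with closure in $U$, and set $V=(t-\rho,t+\rho)$. By (P3), there is a positive contraction $k_0\in\mathrm{Her}(h_U)$ such that $2[k_0]\le[h_U]$ and $[h_{U'}]\le3[l]$, where $l=(k_0-\frac12)_+$. Set $k=8\beta k_0$, $h'=h+k$ and $m=h'_V$.

From $(h-t)^2\le2(h'-t)^2+2k^2$ we get
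$$2\big(\rho^2-(h'-t)^2\big)\le\big(4\rho^2-(h-t)^2\big)_++2k^2.$$
By (C2), $[m]\le[h_{U'}]+[k]\le3[l]+[k]$.

On the other hand, $p_l\le2k_0\le h'/(4\beta)$ and $p_mh'p_m\le\beta$. Hence $\|p_lp_m\|\le\frac12$. The row $z=(m^{1/2},l^{1/2})$ therefore satisfies $z^*z\ge\frac12(m\oplus l)$, while $zz^*=m+l\in\mathrm{Her}(h_U)$. Thus $[m]+[l]\le[h_U]$. Combining the two estimates gives
$$8[m]\le6([m]+[l])+2[k]\le7[h_U].\qquad∎$$

**Lemma 4.3.** *Let $A$ be pure, let $h\in A_+$, let $V\subset(0,\infty)$ be an open interval, and let $\gamma\in V$. Then there is $k\in\mathrm{Her}(h_V)_+$ such that $h'=h+k$ satisfies $1_V(h')=1_V(h)$ and $[h'_V]\le\infty[h'_{V\setminus\{\gamma\}}]$.*

*Proof.* Choose $\eta>0$ with $[\gamma-\eta,\gamma+3\eta]\subset V$. Set $U=(\gamma-\eta,\gamma+\eta)$, $U'=(\gamma-\frac\eta2,\gamma+\frac\eta2)$ and $P=1_U(h)$. Apply (P3) to $[h_{U'}]\ll[h_U]$ to obtain $k_0,k_0'$, and set $k=2\eta k_0$. Then $(\gamma-\eta)P\le h'P\le(\gamma+3\eta)P$, which gives $1_V(h')=1_V(h)$.

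Pass to the quotient by the ideal generated by $h'_{V\setminus\{\gamma\}}$, keeping the notation. We must show that $h'_V=0$ there. We have $h'P=\gamma P$, so $k=(\gamma-h)P\le\eta$. Thus $k_0\le\frac12$, and consequently $h_{U'}=0$. It follows that $k=(\gamma-h)P$ has support $P$. Since $k_0'$ is supported under $P$ and is orthogonal to $k$, it is zero. Then $k_0=0$, and so $P=0$. Hence $h'=h$ has no spectrum at $\gamma$, and $h'_V=0$. ∎

**Lemma 4.4.** *Let $A$ be pure, and let $x,y,m,\tilde m\in\mathrm{Cu}(A)$ satisfy*
$$m\ll\tilde m,\qquad3\tilde m\le y,\qquad x+8\tilde m\le y+m.$$
*Then $x\le y$.*

*Proof.* We may assume that $A$ is stable. Let $x'\ll x$, and choose $m_1$ with $m\ll m_1\ll\tilde m$.

*Step 1: There are $y_1,d$ with $y_1+d\le y$, $x'\ll y_1+m$ and $8m_1\ll d+m$.*

Represent $y$ and $m$ by orthogonal elements $b$ and $k$. By (C4), there are orthogonal $a,c\in\mathrm{Her}(b+k)_+$ and $\eta>0$ with $x'\ll[(a-\eta)_+]$ and $8m_1\ll[(c-\eta)_+]$. Set $T=a-c$, $T_1=p_bTp_b\in\mathrm{Her}(b)$ and $R=p_bTp_k\in A$. Since $\pm(R+R^*)\le\eta+\eta^{-1}R^*R$, we have
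$$\pm T-\eta\le(T_1)_\pm+\eta^{-1}R^*R+|p_kTp_k|.$$
The last two terms belong to $\mathrm{Her}(k)$. By (C2), we can take $y_1=[(T_1)_+]$ and $d=[(T_1)_-]$.

*Step 2: We have $x'\le y$.*

By almost divisibility, there are $z'\ll z''\ll z$ with $2z\le d$ and $8m_1\le3z'+m$. Almost unperforation gives $2m_1\le z'+m$. Choose $y_1'\ll y_1$ with $x'\le y_1'+m$. Applying (O5) to $z''+(y_1+z)\le y$, we find $s$ with
$$z'+s\le y\le z''+s,\qquad y_1'+z''\le s.$$
Then $3m_1\le y\le2s$, so $m_1\le s$. Applying (O5) again, choose $t$ with $m+t\le s\le m_1+t$. We conclude
$$x'\le s+m\le t+2m_1\le t+m+z'\le s+z'\le y.\qquad∎$$

## 5. The Cuntz semigroup of the $\mathcal Z$-stabilization

We first compare soft elements and projections over $A$ and over $A\otimes\mathcal Z$. We then prove that the first-factor embedding induces an order-embedding (Proposition 5.4) which is surjective (Proposition 5.6).

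**5.1.** Until Theorem 5.7, $A$ is stable and pure, and $B=A\otimes\mathcal Z$. We identify $A$ with $A\otimes1$, and let $\iota\colon\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ be the induced map. The algebra $B$ is pure. Since $\mathcal Z$ is simple and nuclear, the ideals of $B$ are the algebras $J\otimes\mathcal Z$ for ideals $J$ of $A$, with quotients $(A/J)\otimes\mathcal Z$. For every C\*-algebra $C$, the inclusion $C\to C\otimes\mathcal Z$ induces an isomorphism in $K$-theory [JS].

**Lemma 5.2.** *If $\iota(x)\le\iota(y)$, then $\hat x\le\hat y$. Moreover, $t\cdot z$ lies in the image of $\iota$ for all $z\in\mathrm{Cu}(B)$ and $t\in(0,\infty)$.*

*Proof.* Let $M$ be the CAR algebra. The unital inclusion $M\to\mathcal Z\otimes M\cong M$ is approximately unitarily equivalent to an isomorphism. Hence $\mathrm{Cu}(A\otimes M)\to\mathrm{Cu}(B\otimes M)$ is an isomorphism. By [APT, Proposition 7.4.14], this means that $\iota$ becomes an isomorphism after tensoring with $\mathrm{Cu}(M)$. The same then holds after tensoring with $[0,\infty]\cong[0,\infty]\otimes_{\mathrm{Cu}}\mathrm{Cu}(M)$.

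By [APT, Lemma 7.5.3 and Proposition 7.3.16], $\iota$ therefore restricts to an order isomorphism of the soft parts, $1'\cdot\mathrm{Cu}(A)\to1'\cdot\mathrm{Cu}(B)$. Both statements now follow from (P2). ∎

**Lemma 5.3.**

1. *Every projection in $B$ is Murray–von Neumann equivalent to a projection in $A$.*
2. *Let $p,q\in A$ be projections, and let $v\in B$ satisfy $v^*v=p$ and $vv^*=q$. Then $uv\in A$ for some $u\in U_0(qBq)$.*

*Proof.* (1) Let $P\in B$ be a projection, generating the ideal $I\otimes\mathcal Z$. With $M$ as above, $I\otimes M\cong I\otimes\mathcal Z\otimes M$ contains a full projection. Hence so does some matrix algebra over $I$, and therefore so does the stable algebra $I$. We can thus write the class of $P$ in $K_0(I\otimes\mathcal Z)\cong K_0(I)$ as the difference of the classes of full projections $p_1,p_2\in I$.

By Theorem 3.6, $P\oplus p_2$ is equivalent to $p_1$ over $B$. Choose $n$ with $[p_2]\le n[P]$. Then $(n+1)[p_2]\le n[p_1]$ in $\mathrm{Cu}(B)$. By Lemma 5.2 and (P1),
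$$[p_2]+\tfrac1{2n}\cdot[p_2]\le[p_1]\quad\text{in }\mathrm{Cu}(A).$$
Since $[p_2]$ is compact, a representative of $\frac1{2n}\cdot[p_2]$ has a cut-down that is full in $I$. By (C3), there is a projection $p_2'\le p_1$ in $A$, equivalent to $p_2$, such that $p_1-p_2'$ is full in $I$. By Theorem 3.6, $p_1-p_2'$ is equivalent to $P$.

(2) The projections $p$ and $q$ generate the same ideal $I$ of $A$ and agree in $K_0(I)$. By Theorem 3.6(2), there is $v_0\in A$ with $v_0^*v_0=p$ and $v_0v_0^*=q$. By Theorem 3.6(1), every class in $K_1(qBq)\cong K_1(qAq)$ is represented by a unitary in $qAq$. After multiplying $v_0$ by such a unitary, we may assume that $u=v_0v^*$ is trivial in $K_1(qBq)$. Theorem 3.6(1), applied to $qBq$, gives $u\in U_0(qBq)$. Finally, $uv=v_0\in A$. ∎

**Proposition 5.4.** *The map $\iota$ is an order-embedding.*

*Proof.* Let $a_0,b\in A_+$ satisfy $a_0\precsim b$ in $B$. Let $\delta>0$ and set $a=(a_0-\delta)_+$. It suffices to show that $a\precsim b$ in $A$.

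*Step 1: We implement the comparison over $A$ modulo an ideal.*

By (C3) and functional calculus, there are positive contractions $e\in C^*(a_0)$ and $g\in C^*(b)$, and $v\in B$, such that
$$ea=a,\qquad v^*v=e,\qquad gv=v.$$
The element $w_0=g-vv^*$ is positive, and $w_0va=0$. Let $J\otimes\mathcal Z$ be the ideal it generates. In the quotient we have $\bar g=\bar v\bar v^*$ and $\bar g\bar v=\bar v$. So $\bar v$ is a partial isometry between the projections $\bar e,\bar g\in A/J$.

Apply Lemma 5.3(2) to $A/J$. The resulting unitary is a product of exponentials, so we obtain a unitary $u\in1+\mathrm{Her}_B(g)$ and $y_0\in A$ with $uv-gy_0\in J\otimes\mathcal Z$. Set
$$x=uva^{1/2},\qquad y=gy_0a^{1/2}\in A,\qquad w=uw_0u^*.$$
Then $x^*x=a$ and $wx=0$. The elements $xx^*$, $yy^*$ and $w$ lie in $\mathrm{Her}_B(b)$, and $w$ generates $J\otimes\mathcal Z$. Moreover,
$$(x-y)^*(x-y)\in(J\cap\mathrm{Her}_A(a))\otimes\mathcal Z.$$

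*Step 2: We cut along a small boundary.*

Let $\varepsilon>0$. Using an approximate unit, choose $\sigma>0$ and a positive contraction $h\in J\cap\mathrm{Her}_A((a-\sigma)_+)$ with $\|(x-y)(1-h)\|\le\varepsilon$. Choose $n$ with $[(h-\frac14)_+]\le n[w]$ in $\mathrm{Cu}(B)$. Apply Lemma 4.2 in $A$, with $U=(\frac14,\frac12)$ and $N=2n+2$, to obtain $h'=h+k$ and $V=(\alpha,\beta)$.

Fix $\gamma\in V$. Set $c=(h'-\gamma)_+$ and $f=\varphi(h')$, where $\varphi$ is $0$ on $[0,\alpha]$, is $1$ on $[\gamma,\infty)$, and is linear in between. Then $cf=c$ and $[f]\le[c]+[h'_V]$. By 4.1, $c\in\mathrm{Her}((h-\frac14)_+)$. Hence, in $\mathrm{Cu}(B)$,
$$(2n+2)[f]\le(2n+2)[c]+[h_U]\le(2n+1)([c]+[w]).\tag{5.1}$$
Again by 4.1, $1-f$ is supported under $1_{[0,1/2)}(h)$. Thus $z=y(1-f)\in A$ satisfies
$$\|z-x(1-f)\|\le2\varepsilon.\tag{5.2}$$

Writing $x=z+(x(1-f)-z)+xf$, we get $a\le3(z^*z+4\varepsilon^2+faf)$. Set $\rho=5\varepsilon^2$. By (C2) and (C3),
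$$[(a-27\varepsilon^2)_+]\le[(zz^*-\rho)_+]+[f]\quad\text{in }\mathrm{Cu}(A).\tag{5.3}$$

*Step 3: We place $f$ in the unused part of $b$.*

Set $R=(\rho-zz^*)_+^{1/2}\in\tilde A$ and $d=RbR$. Then $d$ and $(zz^*-\rho)_+$ are orthogonal elements of $\mathrm{Her}_A(b)$.

Set $\psi=\max(a,\sigma)^{-1}\in\tilde A$, so that $c\psi a=c$. Consider
$$m=x\psi c\psi x^*+w\in\mathrm{Her}_B(b).$$
The two summands are orthogonal, and the first is equivalent to $c^{1/2}\psi c^{1/2}\sim c$. Thus $[m]=[c]+[w]$. Further, $mx(1-f)=x\psi c(1-f)=0$, so (5.2) gives $\|p_mz\|\le2\varepsilon$. It follows that
$$mR^2m\ge m(\rho-zz^*)m\ge\varepsilon^2m^2.$$
By (C1), $m\precsim Rm^2R\precsim d$ in $B$. Together with (5.1), this gives $(2n+2)[f]\le(2n+1)[d]$ in $\mathrm{Cu}(B)$.

By Lemma 5.2 and (P1), $[f]\le[d]$ in $\mathrm{Cu}(A)$. Now (5.3) gives $(a-27\varepsilon^2)_+\precsim b$ in $A$. Since $\varepsilon$ was arbitrary, $a\precsim b$ in $A$. ∎

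**Lemma 5.5.** *Let $g\in B$ be a positive contraction, set $j=[g-g^2]$, and let $0<\eta\le\frac12$. Then there is $y$ in the image of $\iota$ with*
$$y\le[g]\le y+\eta\cdot j,\qquad\widehat{[g]}\le2\hat y.$$

*Proof.* Let $J\otimes\mathcal Z$ be the ideal generated by $g-g^2$, so that $\bar g$ is a projection. By Lemma 5.3(1) for $A/J$, there are $x_0\in gB$ and a positive contraction $e_0\in A$ with $\bar x_0^*\bar x_0=\bar e_0$ and $\bar x_0\bar x_0^*=\bar g$. Replacing them by $x_0(1-u)$ and $(1-u)e_0(1-u)$, for $u$ in an approximate unit of $J$, we may assume $\|x_0^*x_0-e_0\|\le\frac14$.

Set $e=(2e_0-1)_+$ and $x=x_0e$. Then $\frac14e^2\le x^*x\le\|x_0\|^2e^2$. So (C3) provides an embedding
$$\Phi\colon\mathrm{Her}_B(e)\to\mathrm{Her}_B(g)$$
that preserves Cuntz classes, and hence preserves membership in $J\otimes\mathcal Z$. Since $\Phi(x^*x)=xx^*$, the image of $\Phi(e)$ in the quotient is $\bar g$.

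For $U=(\frac13,\frac23)$ we have $[e_U]\ll[e-e^2]\le\infty j$, so a finite multiple of $j$ dominates $[e_U]$. Apply Lemma 4.2 in $A$ with large $N$, and then Lemma 4.3. Using (P1), we obtain $h\in e+\mathrm{Her}_A(e_U)_+$, an open interval $V\subset U$ and $\gamma\in V$ such that
$$[h_V]\le\tfrac\eta2\cdot j,\qquad[h_V]\le\infty[h_{V\setminus\{\gamma\}}].\tag{5.4}$$

Set $H=\Phi(h)$, $R=(\gamma-H)_+\in\tilde B$, $c=[RgR]$ and
$$y=[(h-\gamma)_+]+1'\cdot c.$$
By Lemma 5.2, $y$ lies in the image of $\iota$. Since $RgR$ and $(H-\gamma)_+$ are orthogonal elements of $\mathrm{Her}_B(g)$, we have $y\le[g]$.

Choose an open interval $V'\ni\gamma$ with closure in $V$, and set $m=[h_{V'}]$. The element $R^2+(H-\gamma)_++H_{V'}$ is invertible in $\tilde B$. Compressing it by $g^{1/2}$ gives
$$[g]\le[(h-\gamma)_+]+c+m.\tag{5.5}$$
Since $\bar H=\bar g$, we have $RgR\in J\otimes\mathcal Z$. Thus every $c'\ll c$ satisfies $c'\le nj$ for some $n\geq1$, and then
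$$c'\le1'\cdot c'+\tfrac\eta{2n}\cdot c'\le1'\cdot c+\tfrac\eta2\cdot j.$$
Hence $c\le1'\cdot c+\frac\eta2\cdot j$. With (5.4) and (5.5), this gives $[g]\le y+\eta\cdot j$.

Finally, $[h_{(0,\gamma)}]=[RHR]\le c$ by (C1). So (5.4) gives $m\ll[h_V]\le\infty y$. If a functional $\lambda$ is finite on $y$, it is therefore finite on $m$, and by (5.5) also on $[g]$. Since $j\le[g]$, we have $\lambda([g])\le\lambda(y)+\frac12\lambda([g])$, and so $\lambda([g])\le2\lambda(y)$. ∎

**Proposition 5.6.** *The map $\iota$ is surjective.*

*Proof.* Let $x'\ll x$ in $\mathrm{Cu}(B)$. Since $\iota$ is an order-embedding that preserves suprema of increasing sequences, it suffices to find an element of its image between $x'$ and $x$.

Choose $b\in B_+$ with $[b]=x$ and $x'\le[(b-3)_+]$. Both conditions persist if we add a positive element of $\mathrm{Her}(b)$ to $b$. By Lemma 4.3 in $B$, we may therefore assume
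$$[b_{(0,3)}]\le\infty(w_0+w_1),\qquad\text{where }w_0=[b_{(0,1)}],\quad w_1=[b_{(1,3)}].$$
Set $g=\min(1,(b-1)_+)$ and $w=w_1+1'\cdot w_0$. Then $x'+w_1\le[g]$ and $[g]+w_0\le x$. Moreover,
$$j:=[g-g^2]=[b_{(1,2)}]\ \ll\ \tilde j:=[b_{(1/2,5/2)}]\ \ll\ \infty w.$$
Choose $n\geq1$ with $\tilde j\le nw$, and set $\eta=1/(20n)$.

Take $y$ from Lemma 5.5, and set $y_1=y+1'\cdot w_0$. Then $y_1$ lies in the image of $\iota$, and we have $y_1\le x$ and $\hat w\le2\hat y_1$. Set $m=\eta\cdot j$ and $\tilde m=(2\eta)\cdot\tilde j$. Then $m\ll\tilde m$ and $\widehat{\tilde m}\le\frac1{10}\hat w$. By (P1), $8\tilde m\le w$ and $3\tilde m\le y_1$. Hence
$$x'+8\tilde m\le x'+w\le[g]+1'\cdot w_0\le y_1+m.$$
Lemma 4.4 gives $x'\le y_1$, as required. ∎

**Theorem 5.7.** *Let $A$ be a C\*-algebra. Then the following are equivalent:*

1. *$A$ is pure.*
2. *$\mathrm{Cu}(A)\cong Z\otimes_{\mathrm{Cu}}\mathrm{Cu}(A)$.*
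3. *The first-factor embedding induces an isomorphism $\mathrm{Cu}(A)\to\mathrm{Cu}(A\otimes\mathcal Z)$.*
4. *$\mathrm{Cu}(A)$ is isomorphic to the Cuntz semigroup of a $\mathcal Z$-stable C\*-algebra.*

*Proof.* Statements (1) and (2) are equivalent by [APT, Theorem 7.3.11]. Propositions 5.4 and 5.6, applied to $A\otimes\mathcal K$, show that (1) implies (3). Clearly (3) implies (4), and (4) implies (1) because $\mathcal Z$-stable algebras are pure. ∎

## 6. Examples and applications

The first application concerns [APT, Problem 6.4.11]. For pure algebras, it removes the exclusion of $\mathcal Z$ from [APT, Proposition 7.6.3].

**Corollary 6.1.** *Let $A$ be pure. Then $\tau_{A,\mathcal Z}$ is an isomorphism. Consequently, $\mathrm{Cu}(A\otimes D)\cong\mathrm{Cu}(A)\otimes_{\mathrm{Cu}}\mathrm{Cu}(D)$ for every strongly self-absorbing C\*-algebra $D$ satisfying the UCT.*

*Proof.* The map $x\mapsto x\otimes1$ is an isomorphism $\mathrm{Cu}(A)\to\mathrm{Cu}(A)\otimes_{\mathrm{Cu}}Z$, by [APT, Theorems 7.1.13 and 7.3.11]. Its composition with $\tau_{A,\mathcal Z}$ is the isomorphism of Theorem 5.7(3). The case $D\not\cong\mathcal Z$ is [APT, Proposition 7.6.3]. ∎

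Since an extension is pure exactly when its ideal and quotient are [PTV], we also obtain a permanence result.

**Corollary 6.2.** *Let $I$ be an ideal in a C\*-algebra $A$. Then condition (3) of Theorem 5.7 holds for $A$ if and only if it holds for $I$ and $A/I$.*

One might hope that divisibility is needed only for surjectivity, so that $\iota$ would be an order-embedding whenever $\mathrm{Cu}(A)$ is almost unperforated. This is false.

**Example 6.3.** Consider the Toeplitz extension
$$0\to\mathcal K\to E\to C(S^3)\to0,$$
whose index map is an isomorphism. Let $e\in\mathcal K$ be a rank-one projection. Then $e$ vanishes in $K_0(E)$, so $[1]+[e]=[1]$ in $\mathrm{Cu}(E\otimes\mathcal Z)$ by Theorem 3.6. On the other hand, every unitary in $C(S^3)$ is null-homotopic, so every isometry in $E$ has index zero and is unitary. Hence $[1]+[e]\ne[1]$ in $\mathrm{Cu}(E)$, and $\iota$ is not injective.

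We show that $\mathrm{Cu}(E)$ is almost unperforated. Let $(n+1)x\le ny$, with $y=[b]$. If $y\in\mathrm{Cu}(\mathcal K)=\overline{\mathbb N}$, then clearly $x\le y$. Otherwise $b$ has infinite rank, so $\infty[e]\le y$. We may therefore assume $\bar x\ne0$ in $\mathrm{Cu}(C(S^3))$.

By [RT], a countably generated Hilbert module over a locally compact space of dimension $d$ embeds into another one if the fibre dimensions of the second exceed those of the first by at least $(d-1)/2$ everywhere. We apply this on the open set where $\bar x$ has nonzero rank. It gives $\bar x\le\bar y$, and so $x\le y+\infty[e]$.

The rank of $\bar b$ is at least $2$ somewhere. Two local orthonormal sections then give a copy of $C_0(W,M_2)$ in $\mathrm{Her}(\bar b)$, for an open ball $W\subset S^3$. Its unitization contains a unitary that generates $K_1(C(S^3))$. This unitary or its adjoint lifts to an element of $1+\mathrm{Her}(b)$ of index $-1$.

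The algebra $\mathrm{Her}(b)$ contains all compact operators on the closure of the range of $b$. We can thus choose the lift to be an isometry $s$ with $1-ss^*$ of rank one. Then $sbs^*$ and $1-ss^*$ are orthogonal elements of $\mathrm{Her}(b)$, so $y+[e]=y$. It follows that $x\le y+\infty[e]=y$.

## 7. Concluding remarks and open problems

By Theorem 5.7, pure C\*-algebras and $\mathcal Z$-stable C\*-algebras realize exactly the same Cuntz semigroups. These semigroups need not be nearly unperforated: Liu and Zhang [LZ] recently disproved [APT, Conjecture 5.6.18].

Our arguments leave two questions open.

1. Theorem 3.6(1) assumes a unit. Is every nonunital, pure C\*-algebra $K$-stable?
2. The map $\tau_{A,\mathcal Z}$ is an isomorphism for pure algebras and for AF-algebras, but not for $C([0,1])$. For which C\*-algebras exactly is it an isomorphism?

## References

- [APT] R. Antoine, F. Perera, H. Thiel, *Tensor products and regularity properties of Cuntz semigroups*, Mem. Amer. Math. Soc. 251 (2018); arXiv:1410.0483.
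- [APTV] R. Antoine, F. Perera, H. Thiel, E. Vilalta, *Pure C\*-algebras*, arXiv:2406.11052.
- [Cu] J. Cuntz, *K-theory for certain C\*-algebras*, Ann. of Math. 113 (1981).
- [Hu] S. Hua, *K-stability of $\mathcal Z$-stable C\*-algebras*, Internat. J. Math.
- [Ji] X. Jiang, *Nonstable K-theory for $\mathcal Z$-stable C\*-algebras*, preprint, 1997.
- [JS] X. Jiang, H. Su, *On a simple unital projectionless C\*-algebra*, Amer. J. Math. 121 (1999).
- [Ki] E. Kirchberg, *The classification of purely infinite C\*-algebras using Kasparov's theory*, unpublished manuscript.
- [Li] H. Lin, *Strict comparison and stable rank one*, arXiv:2301.09250.
- [LZ] Z. Liu, T. Zhang, *Approximate subhomogeneity in extensions of C\*-algebras of real rank zero*, arXiv:2611.41783.
- [OA] OpenAI, *Cuntz comparison and Jiang–Su absorption*, preprint, 2026, github.com/openai/math.
- [PTV] F. Perera, H. Thiel, E. Vilalta, *Extensions of pure C\*-algebras*, arXiv:2506.10529.
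- [Ri] M. Rieffel, *The homotopy groups of the unitary groups of non-commutative tori*, J. Operator Theory 17 (1987).
- [RT] L. Robert, A. Tikuisis, *Hilbert C\*-modules over a commutative C\*-algebra*, Proc. Lond. Math. Soc. 102 (2011).
- [Rø] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.
- [SV] A. Seth, E. Vilalta, *Continuous functions over a pure C\*-algebra*, arXiv:2602.14809.
- [To] A. S. Toms, *A simple C\*-algebra which is not $K_1$-injective*, arXiv:2609.09535.
- [Wi] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
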